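\documentclass{amsart}
\usepackage{amssymb,tikz-cd,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{quest}[thm]{Question}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\cPic}{\mathcal{P}\mathrm{ic}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\SP}{\mathbb{S}}
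\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}

\title{The telescopic Picard group has uncountable rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
At every prime $p$ and height $n\ge 2$, we show that the kernel of $\Pic(\Sp_{T(n)})\to\Pic(\Sp_{K(n)})$ contains an infinite product of copies of $\Z_p$. This subgroup is detected in the Picard groups of $T(n)$-local generalized Moore algebras. The same method shows that the rational homotopy of the $T(n)$-local sphere has uncountable dimension over $\Q_p$ in every positive odd degree.
\end{abstract}
\maketitle

\section{Introduction}
An invertible module over a complete noetherian ring can be recovered from its reductions modulo the powers of an ideal of definition. In chromatic homotopy theory, the part of these quotients is played by a tower $\{M_i\}$ of generalized Moore algebras of type $n$, whose multiplications come from \cite{Bur}. This picture applies both to the $K(n)$-local sphere and to the $T(n)$-local, or telescopic, sphere. The latter is the one that governs $v_n$-periodic homotopy groups, and Burklund--Hahn--Levy--Schlank \cite{BHLS} proved that the two differ when $n\ge2$.

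The $K(n)$-local side has strong finiteness properties. Li--Zhang \cite{LZ} proved that $\Pic(\Sp_{K(n)})\cong\lim_i\Pic(L_{K(n)}M_i)$, and Levy--Li--Zhang \cite{LLZ} showed that every group in this tower is finite. Barthel--Schlank--Stapleton--Weinstein \cite{BSSWpic} confirmed Hopkins' prediction that the limit has $\Z_p$-rank $2$ for $n\ge2$. Our main result is that the telescopic Picard group is instead as large as its cardinality allows.

\begin{thm}[\ref{thm:pic}]\label{thm:A}
Let $p$ be any prime and let $n\ge 2$.
\begin{enumerate}
\item The kernel of $\Pic(\Sp_{T(n)})\to\Pic(\Sp_{K(n)})$ contains a subgroup $\prod_{\N}\Z_p$, which maps isomorphically onto a closed subgroup of $\lim_i\Pic(L_{T(n)}M_i)$.
\item For each $t\ge1$, the image of $\Pic(\Sp_{T(n)})$ in $\Pic(L_{T(n)}M_i)$ contains $\bigoplus_\N\Z/p^t$ for all sufficiently large $i$.
\end{enumerate}
\end{thm}

In particular, $\Pic(\Sp_{T(n)})$ is neither compact nor topologically finitely generated in the topology defined by the Moore tower.

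Our method applies to every even homotopy group of the Picard space, and thus to the odd homotopy groups of the sphere. Recall that $\pi_j\SP_{K(n)}\otimes\Q=0$ for $j>0$ by \cite{BSSWrat}, and that each $\pi_j\SP_{K(n)}$ is a finitely generated $\Z_p$-module according to \cite{OAI}.

\begin{thm}[\ref{thm:homotopy}]\label{thm:B}
Let $p$ be any prime, let $n\ge2$, and let $j$ be positive and odd. The kernel of $\pi_j\SP_{T(n)}\to\pi_j\SP_{K(n)}$ contains $\prod_\N\Z_p$, and
\[\dim_{\Q_p}\big(\pi_j\SP_{T(n)}\otimes\Q\big)=2^{\aleph_0}.\]
\end{thm}

Carmeli--Schlank--Yanovski \cite{CSY} found torsion classes in $\Pic(\Sp_{T(n)})$, and Keidar \cite{Kei} constructed the subgroup of rank one generated topologically by $\Sigma\SP_{T(n)}$. The closest statements to ours appear in the introduction of \cite{BHLS}, as goals of forthcoming work of those authors with Carmeli and Yanovski. They are that the kernel in Theorem \ref{thm:A} is infinite, and that every telescope $T(n)$ has some homotopy group which is not finitely generated. Both follow from Theorems \ref{thm:pic} and \ref{thm:homotopy}, the second by the thick subcategory theorem. Neither announced statement concerns ranks or rational homotopy. We have not seen the announced proofs.

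The invertible objects we use are explicit. The cyclotomic extensions of \cite{CSY} give a tower of $\Z/p^k$-Galois extensions $R_k$ of $\SP_{T(n)}$. For the standard character $\lambda$ of $\Z/p^k$, we set
\[\Lambda_k=(R_k\otimes S^\lambda)^{h\Z/p^k}.\]
Descending representation spheres is a familiar source of invertible objects; see for instance \cite{BGHS}. Every $\Lambda_k$ becomes $S^2$ after $K(n)$-localization. However, we show in Proposition \ref{prop:diverge} that the sequence $(\Lambda_k)$ has no convergent subsequence.

The reason is as follows. Given a convergent subsequence, we invert the Euler classes of the $\Lambda_k$ in a reduced power of $\SP_{T(n)}$. This produces an $\EE_\infty$-ring $D$ whose $K(n)$-localization has a unit of degree $2$. Power operations and formal groups with complex multiplication then show that the Morava stabilizer group acts on the Lubin--Tate homology of $D$ with torsion inertia groups. It follows that the trace maps of the cyclotomic tower over $D$ are surjective modulo a Moore algebra, and this contradicts the failure of cyclotomic descent proved in \cite{BHLS}. An $S^1$-equivariant $v_n$-self map and the Baire category theorem turn this divergence into a statement about rank. We use no computation from \cite{BHLS}, only its conclusion.

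Two auxiliary results, Theorem \ref{thm:lift} and Proposition \ref{prop:relation}, are forms of the periodicity theorem of \cite{HS}. They are of the same kind as the recent equivariant periodicity theorem of Burklund--Hausmann--Levy--Meier \cite{BHLM}, and we do not claim them as new. We prove them directly, using Jeff Smith's idempotents \cite[Appendix C]{Rav} and the thick subcategory argument of \cite{HS}.

\subsection*{Future directions}
Theorem \ref{thm:A} concerns the kernel of the comparison map. At large primes, \cite{BSSWpic} suggests the following test for its image.
\begin{quest}
Does the determinant sphere lift to $\Pic(\Sp_{T(n)})$ when $n\ge2$?
\end{quest}
The classes behind Theorem \ref{thm:B} come from the $S^1$-transfer, which accounts for the restriction on degrees.
\begin{quest}
Is $\pi_j\SP_{T(n)}\otimes\Q$ infinite dimensional for all $j\in\Z$ when $n\ge2$?
\end{quest}

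\subsection*{Notation and conventions}
\begin{enumerate}
\item We put $q=p^n$ and $\cC=\Sp_{T(n)}$, with unit $\one$ and Picard space $\cPic(\cC)$. Tensor products and colimits of objects of $\cC$ are formed in $\cC$, except in \S\ref{sec:lift}, where they are formed in spectra. The two agree after tensoring with a finite spectrum of type $n$.
\item $E$ is the Lubin--Tate theory of a height $n$ formal group $H$ over $\Fb$, and $\G=\Aut(\Fb,H)$. We write $\mf\subset E_0$ for the maximal ideal, fix a unit $\beta\in E_2$, and put $E_*Y=\pi_*(E\otimes Y)$.
\item From now on, $M_i$ denotes the $T(n)$-localization of the Moore tower of \cite[Proposition 2.1.4]{LZ}. We discard its first terms so that it is a tower of $\EE_3$-rings, and put $M=M_1$. We use the following standard properties \cite{HoSt}. We have $E_*M_i=E_*/I_i$ for an $\mf$-primary ideal $I_i$. The functor $M_i\otimes-\colon\cC\to\Sp$ is conservative and preserves colimits. Every $Y\in\cC$ is the limit of $\{M_i\otimes Y\}$, and $M_r\to\{M_r\otimes M_i\}_i$ is a pro-equivalence.
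\item A $p$-local spectrum is \emph{pure} if it is $K(m)$-acyclic for all $0\le m\le\infty$ with $m\ne n$. An example is $M_i\otimes Y$ for $Y\in\cC$. By the \emph{nilpotence theorem} \cite[Theorem 3]{HS}, the kernel of the $E$-Hurewicz map of a pure ring spectrum consists of nilpotent elements. Applied to endomorphism rings, this shows that an $E$-acyclic perfect module over a pure $\EE_1$-ring is zero.
\item $\Sp^{S^1}$ is the category of genuine $S^1$-spectra, $\lambda$ is the standard character, and $\lambda^p$ is its $p$-th tensor power. Dimensions of representations are complex dimensions.
\end{enumerate}

\section{Tools for studying telescopic Picard groups}\label{sec:tools}
This section supplies three independent tools. The first deduces large rank from the divergence of a sequence. The second lifts classes from $E$-homology to homotopy. The third restricts the classes of nonzero degree in an $\EE_\infty$-ring on whose $E$-homology $\G$ acts with large inertia.

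\subsection{The Moore tower}
For $d\ge0$, put $\Gamma^d=\pi_{2d}\cPic(\cC)$. Thus $\Gamma^0=\Pic(\cC)$ and $\Gamma^d=\pi_{2d-1}\one$ for $d\ge1$. Let $\Gamma^d_i$ be the image of $\Gamma^d$ in $\pi_{2d}\cPic(\Mod(M_i))$, and give $\widehat\Gamma^d=\lim_i\Gamma^d_i$ the limit topology. A sequence in $\Gamma^d$ \emph{converges} if its image in each $\Gamma_i^d$ is eventually constant. The following lemma adapts an argument of \cite{LZ}. We must allow for a $\lim^1$ term, which vanishes $K(n)$-locally.

\begin{lem}\label{lem:milnor}
The map $\Gamma^d\to\widehat\Gamma^d$ is surjective, and every homomorphism from a torsion-free abelian group to $\widehat\Gamma^d$ lifts to $\Gamma^d$. Moreover, $|\Gamma^d|\le2^{\aleph_0}$.
\end{lem}
\begin{proof}
Let $\mathcal P_i\subset\cPic(\Mod(M_i))$ consist of the components in $\Gamma^0_i$. We claim that $\cPic(\cC)\to\lim_i\mathcal P_i$ is an equivalence. It is fully faithful because $Y\simeq\lim_iM_i\otimes Y$ for all $Y$.

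Given $(N_i)\in\lim_i\mathcal P_i$, put $X=\lim_iN_i$. Fix $r$, and let $L_s=\fib(M_r\otimes M_s\to M_r)$ for $s\ge r$. This tower is pro-zero. The fiber of $M_r\otimes X\to N_r$ is $\lim_sL_s\otimes_{M_s}N_s$. Writing $N_{s'}\simeq M_{s'}\otimes X'$, the transition map from stage $s'$ to stage $s$ is $(L_{s'}\to L_s)\otimes X'$, which is null for $s'\gg s$. Hence $M_r\otimes X\simeq N_r$.

In particular $M\otimes X$ is dualizable in $\cC$. So $\hom(X,\one)\otimes Y\to\hom(X,Y)$ is an equivalence after tensoring with $M^\vee$, and $X$ is dualizable. Its evaluation map is an equivalence after base change to $M$, so $X$ is invertible. This proves the claim.

The Milnor sequence now shows that $\Gamma^d\to\widehat\Gamma^d$ is surjective, with kernel of the form $\lim^1A_i$. This kernel is a quotient of $\prod A_i/\bigoplus A_i$, which is algebraically compact \cite[\S42]{Fuc}. Therefore $\mathrm{Ext}^1(T,\lim^1A_i)=0$ for torsion-free $T$, which gives the lifts. Finally, $\pi_*M_i$ is countable, so there are countably many perfect $M_i$-modules. The Milnor sequence then bounds $|\Gamma^d|$.
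\end{proof}

\begin{prop}\label{prop:baire}
Suppose that a sequence $(\nu_k)$ in $\Gamma^d$ has the following properties.
\begin{enumerate}
\item[(a)] Each $\nu_k$ maps to zero in $\pi_{2d}\cPic(\Sp_{K(n)})$.
\item[(b)] For each $i$, a single power of $p$ kills the images of all the $\nu_k$ in $\Gamma^d_i$.
\item[(c)] For each $t\ge0$, the sequence $(p^t\nu_k)$ has no convergent subsequence.
\end{enumerate}
Then the kernel of $\Gamma^d\to\pi_{2d}\cPic(\Sp_{K(n)})$ has a subgroup mapping isomorphically onto a closed subgroup $\prod_\N\Z_p$ of $\widehat\Gamma^d$. For each $t\ge1$, the group $\Gamma_i^d$ contains $\bigoplus_\N\Z/p^t$ for all large $i$.
\end{prop}
\begin{proof}
Let $\Delta\subset\widehat\Gamma^d$ be the closed subgroup generated by the $\nu_k$. By (b), it is a completely metrizable $\Z_p$-module, and every open subgroup contains some $p^s\Delta$.

We first show that $\Delta$ has infinite rank. Otherwise, there is a finitely generated, and hence compact, submodule $\Delta_0$ with $\Delta/\Delta_0$ torsion. The closed subgroups $\{x:p^tx\in\Delta_0\}$ cover $\Delta$. By the Baire category theorem one of them is open. Then $p^{s+t}\Delta\subset\Delta_0$ for some $s$, contradicting (c).

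We may therefore inductively choose linearly independent elements $x_1,x_2,\dots$ of $\Delta$, and a basis of open subgroups $V_1\supset V_2\supset\cdots$, such that $x_{r+1}\in V_r$ and $V_r$ misses the compact set
\[\Big\{\sum_{i\le r}c_ix_i\;:\;c\in\Z_p^r\setminus p^r\Z_p^r\Big\}.\]
The map $\prod_\N\Z_p\to\Delta$ given by $c\mapsto\sum c_ix_i$ is continuous. If $c$ is in its kernel, then $\sum_{i\le r}c_ix_i\in V_r$, so $p^r$ divides $c_1,\dots,c_r$ for every $r$. Thus the map is a closed embedding.

Lift it to $\Gamma^d$ by Lemma \ref{lem:milnor}. The group $\pi_{2d}\cPic(\Sp_{K(n)})$ injects into $\lim_i\pi_{2d}\cPic(\Mod(L_{K(n)}M_i))$, by \cite{LZ} for $d=0$, and because $L_{K(n)}M_i$ has finite homotopy groups for $d>0$. By (a), our lift lands in the required kernel.

For the last assertion, (c) and a diagonal argument show that $p^{t-1}\Delta$ has infinite image in $\Gamma^d_i$ for all large $i$. The image of $\Delta$ is a $p$-group of finite exponent, and so is a sum of cyclic groups. Infinitely many of these have order at least $p^t$.
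\end{proof}

\subsection{Lifting invariant classes}\label{sec:lift}
The rings to which we apply the next theorem include sums of tensor powers of an invertible object. These need not be $\EE_3$-rings, so we use a weaker notion.

\begin{defn}
A \emph{weakly commutative ring} is a commutative monoid in the homotopy category of $\EE_1$-rings.
\end{defn}
Every $\EE_3$-ring is weakly commutative. By the Eckmann--Hilton argument, the $\EE_1$-map $\mu\colon B\otimes B\to B$ of a weakly commutative ring refines the multiplication of $B$. In particular, $B$ is homotopy commutative.

\begin{thm}\label{thm:lift}
Let $B$ be a pure weakly commutative ring with $p$ nilpotent in $\pi_0B$. If $y\in E_0B$ is $\G$-invariant, then $y^{p^s}$ is in the image of $\pi_0B$ for some $s$.
\end{thm}

We will repeatedly use the following consequence of the binomial theorem:
\begin{equation}\label{eq:frob}
\text{if $a,b$ commute and both $p$ and $a-b$ are nilpotent, then $a^{p^s}=b^{p^s}$ for $s\gg0$.}
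\end{equation}
Put $A=E\otimes B$. The $\EE_\infty$-ring $E[y]=E\otimes\Sigma^\infty_+\N$ is the free $\EE_1$-$E$-algebra on one generator, so $y$ defines an $\EE_1$-map $E[y]\to A$.

\begin{lem}\label{lem:monoid}
After replacing $y$ by a $p$-power, $E[y]\to A$ is a map of monoids in the homotopy category of $\EE_1$-$E$-algebras.
\end{lem}
\begin{proof}
We must compare two maps $E[y_1]\otimes_EE[y_2]\to A$ which agree on each factor. They are classified by elements $z,z'\in\pi_0\mathfrak Z$, where $\mathfrak Z$ is the centralizer of $E[y_2]\to A$ \cite[\S5.3.1]{HA}. This is the fiber of the commutator with $y$ on $A$. Hence $\pi_0\mathfrak Z$ is a square-zero extension of $\pi_0A$ by the symmetric bimodule $\pi_1A$. Both $z$ and $z'$ lift $y$, so $z^{p^s}=z'^{p^s}$ by \eqref{eq:frob}. The two maps therefore agree on $E[y_1^{p^s}]\otimes_EE[y_2^{p^s}]$.
\end{proof}

We make this replacement from now on. Restriction along $A\otimes_EE[y]\to A\otimes_EA\to A$ equips every $A$-module with a natural endomorphism, again denoted $y$. A \emph{$y$-map} of a perfect $B$-module is an endomorphism $f$ with $E\otimes f\simeq y^{p^s}$ for some $s$.

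An endomorphism of a perfect $A$-module which is locally nilpotent on homotopy groups has zero telescope, and so is nilpotent. By \eqref{eq:frob}, if $E_*f-y^{p^s}$ is locally nilpotent, then a power of $f$ is a $y$-map.

\begin{lem}\label{lem:thick}
The perfect $B$-modules admitting a $y$-map form a thick subcategory.
\end{lem}
\begin{proof}
Closure under shifts and retracts follows from the naturality of $y$. Let $f,f'$ be $y$-maps of $Y,Y'$, which we may take to have the same $s$. Restriction along $\mu$ gives $\map_B(Y,Y')$ a $B$-module structure, naturally in both variables. This module is perfect, as one checks for $Y=Y'=B$.

Composition with $f$ and composition with $f'$ are commuting endomorphisms of this module which agree on $E$-homology. Their difference is nilpotent after tensoring with $E$, and hence nilpotent by the nilpotence theorem. By \eqref{eq:frob}, after replacing $f$ and $f'$ by a common $p$-power we have $f'h\simeq hf$ for every $h\colon Y\to Y'$. If $f''$ is an induced endomorphism of the cofiber of $h$, the long exact sequence shows that $E_*f''-y^{p^s}$ squares to zero. So a power of $f''$ is a $y$-map.
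\end{proof}

The next lemma is the even case of Jeff Smith's construction.
\begin{lem}\label{lem:smith}
For each $r\ge1$, there are an integer $m$ and an idempotent $e\in\Z_{(p)}[\Sigma_m]$ with $e(\Z_{(p)}^r)^{\otimes m}\ne0$ and $e(\Z_{(p)}^{r-1})^{\otimes m}=0$.
\end{lem}
\begin{proof}
Take the Young diagram with rows of lengths $(p-1)r,(p-1)(r-1),\dots,p-1$. For $1\le c\le p-1$, the box in row $i$ and column $(p-1)(b-1)+c$ has hook length $p(r-i-b+2)-c$, which is prime to $p$. So the Young symmetrizer divided by the product of the hook lengths is a $p$-integral idempotent. Its Schur functor is nonzero exactly in ranks at least $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
By Lemma \ref{lem:thick}, it suffices to find a perfect module $Y$ which has a $y$-map and thickly generates $B$. We construct $Y$ as a sheaf on the projective line supported at the point $y$.

\emph{Step 1: a pencil of maps.} Since $B$ is pure, $\pi_0(E\otimes B\otimes E)$ is the ring of locally constant functions $\G\to E_0B$. So the two images of $y$ in this ring agree. Every map from a finite spectrum to $E$ factors through a finite spectrum with even cells \cite[Proposition 2.12]{HoSt}. By compactness, there are such a spectrum $C$, a map $C\to E$, a lift $\eta\in\pi_0C$ of $1$, and a class $\tilde y\in\pi_0(B\otimes C)$ such that
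\[\tilde y=y\eta\quad\text{in}\quad E_0(B\otimes C)=E_0B\otimes_{E_0}E_0C.\]
The module $E_0C$ is free, say of rank $r$. The class $\eta$ is part of a basis, since $E_0C\to E_0$ sends it to $1$. Choose $e$ and $m$ as in Lemma \ref{lem:smith}.

Let $B_\bullet=B\otimes\Sigma^\infty_+\N^2=B[t_0,t_1]$, graded with $t_0,t_1$ in weight one. For a graded module $L$, put
\[L^{(m)}=B_\bullet\otimes_{B_\bullet^{\otimes m}}L^{\otimes m},\]
using the iterated multiplication $\mu_m$. A permutation $\sigma$, together with a homotopy $\mu_m\sigma\simeq\mu_m$ of graded $\EE_1$-maps, defines a natural endomorphism of $L^{(m)}$. For $L=B_\bullet\otimes C$, this is the permutation $\sigma$ of $B_\bullet\otimes C^{\otimes m}$. Let $\tilde e$ be the linear combination of these endomorphisms corresponding to $e$. We do not need it to be idempotent.

Define
\[N=\operatorname{cofib}\big(t_0\tilde y-t_1\eta\colon B_\bullet(-1)\to B_\bullet\otimes C\big),\qquad Y_\bullet=\fib\big(1-\tilde e\colon N^{(m)}\to N^{(m)}\big).\]
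The natural map $\pi\colon B_\bullet\otimes C^{\otimes m}\to N^{(m)}$ satisfies $\tilde e\pi\simeq\pi e$. Put $O=E[y,t_0,t_1]$ and $\xi=t_0y-t_1$. By Lemma \ref{lem:monoid}, $E\otimes\pi$ is the base change along $O\to E\otimes B_\bullet$ of the $m$-th tensor power over $O$ of
\begin{equation}\label{eq:model}
O\oplus O^{r-1}\longrightarrow O/\xi\oplus O^{r-1}.
\end{equation}

\emph{Step 2: a perfect module with a $y$-map.} After inverting $\xi$ in homotopy groups, \eqref{eq:model} shows that $E_*\pi$ is surjective and kills the image of $e$. Hence $\tilde e$ acts by zero, and $(E_*Y_\bullet)[\xi^{-1}]=0$.

The graded $B[t_1]$-module $Y_\bullet/t_0$ is perfect. So its graded pieces are perfect over $B$, and $t_1$ acts by equivalences in large weights. Since $\xi$ acts on its $E$-homology as $-t_1$, the pieces of large weight are $E$-acyclic, and hence zero. It follows that $t_0\colon Y_i\to Y_{i+1}$ is an equivalence for $i\gg0$. Thus $Y=\colim_{t_0}Y_i$ is a perfect $B$-module. The operator $t_1-y$ is locally nilpotent on $E_*Y$, so $Y$ has a $y$-map.

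\emph{Step 3: generation.} Forget the grading, and base change along the map $A[t_0,t_1]\to A\otimes_EE[y]\to A$ sending $t_0$ to $1$ and $t_1$ to $y$. This carries $E\otimes Y_\bullet$ to the cofiber $Y'$ of an endomorphism of $E\otimes Y$. By Lemma \ref{lem:monoid}, the composite $O\to A$ factors through the $\EE_\infty$-map $O\to E[y]$, which kills $\xi$. So \eqref{eq:model}, and hence $\pi$, becomes a split injection.

Since $(1-\tilde e)\pi e\simeq0$, the nonzero free module $e(A\otimes C^{\otimes m})$ is a retract of $Y'$. Consequently $E\otimes B$ lies in the localizing subcategory of $B$-modules generated by $Y$. Let $B'$ be the finite localization of $B$ away from $Y$. It is a pure ring with $E\otimes B'=0$, so $B'=0$. Therefore $Y$ thickly generates $B$.
\end{proof}

\begin{cor}\label{cor:twisted}
Let $h$ be an exact lax symmetric monoidal functor from finite $S^1$-spectra to $\cC$, and let $Z$ be a virtual representation sphere. If $y\in E_0(M_i\otimes h(Z))$ is $\G$-invariant, then $y^{48p^s}$ lifts to $\pi_0(M_i\otimes h(Z^{\otimes48p^s}))$ for some $s$.
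\end{cor}
\begin{proof}
It suffices to show that the graded tensor algebra on $Z^{\otimes48}$ is weakly commutative. We then apply Theorem \ref{thm:lift} to $M_i\otimes\bigoplus_{m\ge0}h(Z^{\otimes48m})$ and take a homogeneous component of the lift.

The object $Z$ determines an infinite loop map $QS^0\to\cPic(\Sp^{S^1})$. The associated Thom construction is a symmetric monoidal functor from $\EE_1$-spaces over $\N\times QS^0$ to graded $\EE_1$-algebras. It carries $\N$, with structure map $1\mapsto(1,c)$, to the tensor algebra on $Z^{\otimes c}$.

To make addition a map over $\N\times QS^0$, we need a path between two points of
\[\Map_{\EE_1}(\N^2,QS^0)=\Map_*(S^1\times S^1,QS^1).\]
These points agree on $S^1\vee S^1$, so the obstruction lies in $\pi_1\SP$. Given a path, the unit, commutativity and associativity laws are obstructed by elements of $\pi_1\Map_*((S^1)^j,QS^1)$ for $j=1,2,3$. These groups are sums of copies of $\pi_1\SP$, $\pi_2\SP$ and $\pi_3\SP$. Composing with the infinite loop map $b\colon QS^0\to QS^0$ multiplies $c$ and every obstruction by $b$. Hence $c=2\cdot24$ works.
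\end{proof}

\subsection{Inertia and power operations}
\begin{defn}
Let $D$ be an $\EE_\infty$-algebra in $\cC$. An \emph{inertial pair} for $D$ consists of an element $g\in\G$ and a ring map $\phi\colon E_0(M\otimes D)\to\kappa$ to an algebraically closed field, such that $\phi g=\phi$. We also write $\phi$ for the restriction to $E_0D$.
\end{defn}

The ring $\pi_0$ of a $K(n)$-local $\EE_\infty$-$E$-algebra is an algebra over Rezk's monad $\TT$ \cite{Rez}. By a \emph{power operation} we mean an element of the free $\TT$-algebra $E_0\{h\}$ on one generator. The cofreeness theorem of Burklund--Schlank--Yuan \cite[\S3]{BSY}, announced earlier by Rezk, says that reduction modulo $\mf$ gives a bijection
\begin{equation}\label{eq:cofree}
\mathrm{Hom}_{\TT}(A,\pi_0E(\kappa))\cong\mathrm{Hom}_{\Fb\text{-alg}}(A/\mf,\kappa)
\end{equation}
for every $\TT$-algebra $A$ and perfect $\Fb$-algebra $\kappa$. Here $E(\kappa)$ is the Lubin--Tate theory with $\pi_0E(\kappa)=W(\kappa)[[u_1,\dots,u_{n-1}]]$.

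\begin{prop}\label{prop:inertia}
Let $(g,\phi)$ be an inertial pair for $D$ with $g$ of infinite order. Let $z\in E_{2d}D$ be $g$-invariant, where $d\ne0$, and put $f=z\beta^{-d}$.
\begin{enumerate}
\item The element $f$ is not a unit.
\item Let $P\in\tau E_0[\tau]$ have leading coefficient a unit times a nonzero integer. There are a power operation $Q$ with $\phi(Qf)=0$, and a polynomial $P'\in\tau E_0[\tau]$ with unit leading coefficient, such that
\[Q(P(\tau)+h)\equiv P'(\tau)+Q(h)\pmod{\mf}\]
for all elements $\tau,h$ of any $\TT$-algebra.
\end{enumerate}
\end{prop}
\begin{proof}
The map $\phi$ kills $\mf$ and embeds $\Fb$ in $\kappa$. So $g$ acts trivially on $\Fb$, that is, $g\in\Aut(H)$. Thus $g$ acts on $E(\kappa)$, compatibly with its action on $E$ and trivially on $\kappa$. By \eqref{eq:cofree}, $\phi$ lifts uniquely to a $\TT$-algebra map $\Phi\colon E_0D\to\pi_0E(\kappa)$. Since $g$ acts through $\EE_\infty$-maps, $g^{-1}\Phi g$ is another such lift. Hence $\Phi g=g\Phi$.

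Let $K$ be the subfield $\Q_p(g)$ of the division algebra $\End(H)\otimes\Q$. Then $H$ is a formal $\mathcal O_K$-module, where $\mathcal O_K\to\Fb$ is given by the action on its Lie algebra. The ring classifying formal $\mathcal O_K$-module laws is polynomial over $\mathcal O_K$ \cite[\S1]{Dri}. So $H$ lifts to a formal $\mathcal O_K$-module over the ring of integers $\mathcal O$ of the completed maximal unramified extension of $K$.

Let $c\colon E_0\to\mathcal O$ classify this deformation. The element $g$ lifts to an automorphism of it, acting on the Lie algebra by the scalar $g$. Hence $cg=c$ and $c(g\beta/\beta)=g^{\pm1}$, where the sign depends on conventions. For a perfect $\Fb$-algebra $\kappa'$, write
\[c\colon\pi_0E(\kappa')\longrightarrow W(\kappa')\otimes_{W(\Fb)}\mathcal O\]
also for the base change. The invariance of $z$ gives $c\Phi(f)=g^{\mp d}\,c\Phi(f)$. The target is a domain and $g^d\ne1$, so
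\begin{equation}\label{eq:vanish}
c\Phi(f)=0.
\end{equation}
This proves (1).

For (2), let $\varpi$ be a uniformizer of $\mathcal O$. As $c(P)\ne0$, we can write $c(P)=\varpi^eP_1$, where $P_1$ has nonzero reduction $\bar P_1\in\tau\Fb[\tau]$. Each element of $W(\kappa')\otimes_{W(\Fb)}\mathcal O$ has a unique Teichm\"uller expansion $\sum[b_i]\varpi^i$. For $h\in\pi_0E(\kappa')$, let $b(h)\in\kappa'$ be the coefficient $b_e$ of $c(h)$. Then
\begin{equation}\label{eq:digit}
b(P(\tau)+h)=\bar P_1(\tau\bmod\mf)+b(h).
\end{equation}

By \eqref{eq:cofree}, the functor $\kappa'\mapsto\pi_0E(\kappa')$ is represented by the colimit perfection of $E_0\{h\}/\mf$. By the Yoneda lemma, there are $r\ge0$ and a power operation $Q$ with $Q(h)\bmod\mf=b(h)^{p^r}$ for all $\kappa'$ and $h$. By \eqref{eq:cofree} and \eqref{eq:digit}, the element
\[Q(P(\tau)+h)-\bar P_1(\tau)^{p^r}-Q(h)\in E_0\{\tau,h\}/\mf\]
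vanishes in the perfection. After replacing $Q$ by a $p$-power and increasing $r$ accordingly, it is zero. Take $P'\in\tau E_0[\tau]$ to be a lift of $\bar P_1^{p^r}$ of the same degree. Finally, $\phi(Qf)=b(\Phi f)^{p^r}=0$ by \eqref{eq:vanish}.
\end{proof}

\section{Computations with the cyclotomic tower}\label{sec:computations}
We now assume $n\ge2$ and construct sequences satisfying the hypotheses of Proposition \ref{prop:baire}. Put $G_k=\Z/p^k$. Dividing the Galois group $\Z_p^\times$ of the height $n$ cyclotomic tower of \cite{CSY} by its torsion subgroup gives a tower of faithful $G_k$-Galois extensions $\one\to R_k$ in $\cC$. Put $R_\infty=\colim_kR_k$. The full cyclotomic extension is a faithful finite Galois extension of $R_\infty$, so the two have the same Bousfield class. The failure of cyclotomic completeness therefore takes the following form.

\begin{thm}[{\cite[Theorem A and \S1.1]{BHLS}}]\label{thm:bhls}
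The functor $R_\infty\otimes-$ is not conservative on $\cC$.
\end{thm}

On the other hand, all finite Galois extensions of $E$ split \cite[\S10]{Mat}. So the $\EE_\infty$-maps $R_k\to E$ form a $G_k$-torsor $T_k$, and $E_0R_k=\Map(T_k,E_0)$. The group $\G$ acts on these torsors through a homomorphism $\chi\colon\G\to\Z_p$. A point of $\lim_kT_k$ gives a ring map $R_\infty\to E$.

\subsection{Representation spheres and their Euler classes}
\begin{const}
Embed $G_k$ in $S^1$ by $1\mapsto e^{2\pi i/p^k}$, and define
\[\Theta_k\colon\Sp^{S^1}\longrightarrow\cC^{BS^1}\longrightarrow\cC,\qquad Z\longmapsto(R_k\otimes Z)^{hG_k}.\]
By Galois descent, the second functor is symmetric monoidal and $\cC$-linear. Put $\Lambda_k=\Theta_k(S^\lambda)$, and let $a_k\in\pi_0\Lambda_k$ be the image of the Euler class $S^0\to S^\lambda$. We also view $a_k$ as a map $\Lambda_k^{-1}\to\one$. Its cofiber is the $\EE_\infty$-algebra $C_k=\Theta_k(J)$, where $J=(S^1_+)^\vee$.

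We have $\Theta_k(S^{\lambda^p})=\Lambda_{k-1}$. The $p$-th power map $S^\lambda\to S^{\lambda^p}$ therefore gives a map $\Lambda_{k-1}^{-1}\to\Lambda_k^{-1}$ over $\one$. In particular, $a_k$ divides $a_{k-1}$.
\end{const}

\begin{lem}\label{lem:euler}\leavevmode
\begin{enumerate}
\item There are $\EE_\infty$-maps $C_k\to\SP_{K(n)}$. For a virtual representation $W$, we have $L_{K(n)}\Theta_k(S^W)\simeq\Sigma^{2\dim W}\SP_{K(n)}$.
\item There is an integer $j$ such that, for every $N$, the class $a_ja_k^N$ is nonzero in $\pi_0(M\otimes\Lambda_j\otimes\Lambda_k^{N})$ for all large $k$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $S^1/G_k=B\Z$, we have $C_k=R_k^{h\Z}$, compatibly in $k$. Hence $F=\colim_k\Lambda_k^{-1}$ is the fiber of $\one\to R_\infty^{h\Z}$. It is nonzero by Theorem \ref{thm:bhls}. After tensoring with $R_\infty$, the transition maps defining $F$ become multiplication by $p$, so $R_\infty\otimes F=0$. It follows that $F\otimes F\to F$ is an equivalence and that $E\otimes F=0$.

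The vanishing of $E\otimes F$ gives $L_{K(n)}R_\infty^{h\Z}=\SP_{K(n)}$, and hence the maps in (1). The rest of (1) follows from the equivalence of $J$-modules $S^W\otimes J\simeq\Sigma^{2\dim W}J$.

For (2), suppose that $M\otimes a_j^2$ were null for every $j$. Then the equivalence
\[\colim_jM\otimes\Lambda_j^{-2}\otimes F=M\otimes F^{\otimes3}\longrightarrow M\otimes F\]
would be zero on homotopy groups, which is impossible. So we can fix $j$ with $M\otimes a_j^2\ne0$. The object $M\otimes\Lambda_j^{-1}$ is compact, and $F\simeq F^{\otimes N}=\colim_k\Lambda_k^{-N}$ over $\one$. Therefore $M\otimes a_j$ factors through $M\otimes a_k^N$ for all large $k$. For these $k$ we have $M\otimes a_ja_k^N\ne0$.
\end{proof}

The next result is an $S^1$-equivariant $v_n$-self map. Its significance is that the exponent does not depend on $k$.

\begin{prop}\label{prop:relation}
For each $i$ there is an $s$ such that $\Theta_k(S^{48p^s(\lambda^p-q\lambda)})$ is trivial in $\Pic(M_i)$ for all $k\ge0$.
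\end{prop}
\begin{proof}
Let $h(Z)=(\one\otimes Z)^{hS^1}$, and let $x\in E^0(BS^1)$ be a coordinate. The $p$-series satisfies $[p](x)\equiv u(x)x^q\pmod\mf$ for a unit $u(x)$. By \eqref{eq:frob}, there is a power $m$ of $p$ with $[p](x)^m\equiv u(x)^mx^{mq}\pmod{I_i}$. Consider the cofiber sequence
\[Z=S^{m\lambda^p-mq\lambda}\longrightarrow S^{m\lambda^p}\longrightarrow Z'=S^{m\lambda^p}\otimes(S(mq\lambda)_+)^\vee.\]
As $Z'$ is finite and free, $E\otimes M_i\otimes h(Z')\simeq(E\otimes M_i\otimes Z')^{hS^1}$. By the Thom isomorphism, the homotopy groups of this spectrum are $(E_*/I_i)[x]/x^{mq}$. They are even, and the Euler class of $m\lambda^p$ maps to $[p](x)^m=0$ in them.

This Euler class thus has a unique lift $y\in E_0(M_i\otimes h(Z))$, which is $\G$-invariant by uniqueness. Its image in $\pi_0(E\otimes M_i\otimes Z)^{hS^1}\cong(E_0/I_i)[[x]]$ is the unit $u(x)^m$.

By Corollary \ref{cor:twisted}, some $y^{48p^r}$ lifts to homotopy. The lift defines a map $M_i\to M_i\otimes Z^{\otimes48p^r}$ of $M_i$-modules in $\cC^{BS^1}$. Its underlying map is an $E$-equivalence, and hence an equivalence. Now apply $\Theta_k$.
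\end{proof}

\subsection{Inverting Euler classes in a reduced power}
Each $a_k$ is nilpotent on $M$. Lemma \ref{lem:euler} shows that the exponents are unbounded, so the sequence of Euler classes can be inverted in a reduced power.

\begin{const}\label{const:psi}
Fix a sequence $1\le k_1<k_2<\cdots$. For a finite $S^1$-spectrum $Z$, put
\[\Psi(Z)=\colim_m\prod_{i\ge m}\Theta_{k_i}(Z)\in\cC.\]
This is exact and lax symmetric monoidal. It extends to a lax symmetric monoidal functor $\Psi\colon\Sp^{S^1}\to\cC$ which preserves colimits. For $Z$ finite and $X\in\Pic(\cC)$, we have
\begin{equation}\label{eq:reduced}
\pi_*(M_r\otimes X\otimes\Psi Z)=\prod_i\pi_*(M_r\otimes X\otimes\Theta_{k_i}Z)\Big/\bigoplus_i\pi_*(M_r\otimes X\otimes\Theta_{k_i}Z).
\end{equation}
Let $U$ be $\lambda$ or $\lambda\oplus\lambda^p$. Since $S^{\infty U}=\colim_NS^{NU}$ is an idempotent algebra, $D_U=\Psi(S^{\infty U})$ is an $\EE_\infty$-algebra.

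If $W$ is an integral combination of summands of $U$, then the Euler classes give an equivalence $S^W\otimes S^{\infty U}\simeq S^{\infty U}$. We thus have maps $\Psi(S^W)\to D_U$, which are multiplicative in $W$.
\end{const}

\begin{prop}\label{prop:infinite}
For every sequence $(k_i)$, the ring $D=D_U$ has an inertial pair $(g,\phi)$ with $g$ of infinite order.
\end{prop}
\begin{proof}
Let $j$ be as in Lemma \ref{lem:euler}. The Euler class in $\pi_0\Theta_k(S^{NU})$ divides $a_{k-1}^{2N}$. By that lemma and \eqref{eq:reduced},
\begin{equation}\label{eq:nonzero}
a_j\ne0\quad\text{in}\quad\pi_0(M\otimes\Lambda_j\otimes D).
\end{equation}
Suppose that $g$ has finite order in every inertial pair. Put $B=M\otimes D\otimes R_j$, so that $E_0B=\Map(T_j,E_0(M\otimes D))$. The group $\G\times G_j$ acts on this ring with open stabilizers, since $B$ is a filtered colimit of compact objects of $\cC$. Put $A=(E_0B)^\G$.

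We claim that $G_j$ acts freely on the ring maps $\psi\colon A\to\kappa$, for any algebraically closed field $\kappa$. The extensions of $\psi$ to $E_0B$ form a single $\G$-orbit. For finite groups this is \cite[V, \S2.2]{Bou}, and the profinite case follows by compactness. If $\psi\gamma=\psi$ and $\phi$ is an extension of $\psi$, then $\phi\gamma=\phi g$ for some $g\in\G$.

Restricting to the constant functions $E_0(M\otimes D)$, on which $\gamma$ acts trivially, gives an inertial pair. So $g$ has finite order, and $\chi(g)=0$. Then $g$ fixes the idempotents indexed by $T_j$, and $\phi\gamma=\phi$ on these idempotents. Hence $\gamma$ is the identity, proving the claim.

By linear independence of characters, $\sum_\gamma\psi\gamma\ne0$ for every $\psi$. Since $A$ is integral over $A^{G_j}$, the image of $\sum_\gamma\gamma\colon A\to A^{G_j}$ is contained in no maximal ideal. So there is $y\in A$ with $\sum_\gamma\gamma y=1$.

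By Theorem \ref{thm:lift}, some $y^{p^s}$ lifts to a class $z\in\pi_0B$. Its transfer $\tr(z)\in\pi_0(M\otimes D)$ maps to $\sum_\gamma(\gamma y)^{p^s}\in1+pE_0B$. As $E_0(M\otimes D)\to E_0B$ is injective, $\tr(z)-1$ is nilpotent by the nilpotence theorem. Thus $\tr(z)$ is a unit. But $a_j$ vanishes after base change to $R_j$, so $a_j\tr(z)=\tr(a_jz)=0$. This contradicts \eqref{eq:nonzero}.
\end{proof}

\subsection{Picard groups of the telescopic sphere and its quotients}
\begin{prop}\label{prop:diverge}
Let $W$ be an integral combination of $\lambda$ and $\lambda^p$ of dimension $d\ne0$. Then the sequence $(\Theta_k(S^W))_k$ in $\Pic(\cC)$ has no convergent subsequence.
\end{prop}
\begin{proof}
Suppose otherwise. By Lemma \ref{lem:milnor}, there are $X\in\Pic(\cC)$ and $k_1<k_2<\cdots$ such that $\Theta_{k_i}(S^W)$ and $X$ agree in $\Pic(M_i)$ for every $i$. Since $\Pic(\Sp_{K(n)})=\lim_i\Pic(L_{K(n)}M_i)$, Lemma \ref{lem:euler}(1) gives $L_{K(n)}X\simeq\Sigma^{2d}\SP_{K(n)}$.

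Choose classes
\[e_i\in\pi_0(M_i\otimes X^{-1}\otimes\Theta_{k_i}S^W),\qquad e_i'\in\pi_0(M_i\otimes X\otimes\Theta_{k_i}S^{-W})\]
with $e_ie_i'=1$. By \eqref{eq:reduced}, the reductions of $(e_i)_{i\ge r}$ define an element of $\lim_r\pi_0(M_r\otimes X^{-1}\otimes\Psi S^W)$. By the Milnor sequence, it lifts to $e\in\pi_0(X^{-1}\otimes\Psi S^W)$. We obtain $e'\in\pi_0(X\otimes\Psi S^{-W})$ in the same way.

The product $ee'\in\pi_0\Psi(S^0)$ becomes $1$ after tensoring with $M$, and so is a unit. Mapping to $D=D_{\lambda\oplus\lambda^p}$ and localizing, $e$ gives a unit in $\pi_{2d}L_{K(n)}D$. Its image in $E_{2d}D$ is a $\G$-invariant unit. This contradicts Propositions \ref{prop:infinite} and \ref{prop:inertia}(1).
\end{proof}

Taking $W=\lambda$, we see that any given invertible object is equivalent to only finitely many of the $\Lambda_k$.

\begin{thm}\label{thm:pic}
The kernel of $\Pic(\Sp_{T(n)})\to\Pic(\Sp_{K(n)})$ has a subgroup mapping isomorphically onto a closed subgroup $\prod_\N\Z_p$ of $\lim_i\Pic(M_i)$. For each $t\ge1$, the image of $\Pic(\Sp_{T(n)})$ in $\Pic(M_i)$ contains $\bigoplus_\N\Z/p^t$ for all large $i$.
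\end{thm}
\begin{proof}
Put $W=48(\lambda^p-q\lambda)$ and
\[\nu_k=\Theta_k(S^W)\otimes\Theta_0(S^W)^{-1}=\big(\Sigma^{2q-2}\Lambda_{k-1}\otimes\Lambda_k^{-q}\big)^{\otimes48}.\]
We check the hypotheses of Proposition \ref{prop:baire}. Condition (a) is Lemma \ref{lem:euler}(1), and (b) is Proposition \ref{prop:relation}. Condition (c) is Proposition \ref{prop:diverge} for $p^tW$, which has dimension $48p^t(1-q)\ne0$.
\end{proof}

\subsection{Homotopy groups of the telescopic sphere}
For the higher homotopy groups of the Picard space, a convergent subsequence produces only a class with a prescribed pole, rather than a unit. We will turn it into a unit by a power operation, and recognize that unit by the next lemma.

The \emph{leading coefficient} of $w\in E_0(M\otimes\Psi S^{N\lambda})$ is its image in
\[E_0(M\otimes\Psi(S^{N\lambda}\otimes J))\cong E_{-2N}(M\otimes\Psi J).\]
It is multiplicative and $\G$-equivariant, and it vanishes on classes coming from $S^{(N-1)\lambda}$.

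\begin{lem}\label{lem:unit}
If the leading coefficient of $w$ is a unit, then the image of $w$ in $E_0(M\otimes D_\lambda)$ is a unit.
\end{lem}
\begin{proof}
We may replace $w$ by a multiple in the commutative graded ring $\bigoplus_NE_0(M\otimes\Psi S^{N\lambda})$, provided that its leading coefficient is still a unit. Taking the product of the finitely many $\G$-conjugates of $w$, we may assume that $w$ is invariant. By Corollary \ref{cor:twisted}, we may then assume that it comes from $\pi_0(M\otimes\Psi S^{N\lambda})$.

By \eqref{eq:reduced}, this class is represented by $M$-module maps $w_i\colon M\to M\otimes\Lambda_{k_i}^N$. Its image in $\pi_*(M\otimes\Psi J)$ is a unit, because the cofiber of multiplication by it is perfect and $E$-acyclic. So for large $i$, the map $w_i\otimes C_{k_i}$ is an equivalence. By Lemma \ref{lem:euler}(1), $w_i$ is a $K(n)$-equivalence, and hence an equivalence. The inverses define a class in $\pi_0(M\otimes\Psi S^{-N\lambda})$, whose image in $E_0(M\otimes D_\lambda)$ is inverse to $w$.
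\end{proof}

\begin{const}
Fix $d\ge1$. The Adams isomorphism identifies $\pi_{2d}^{S^1}(S^{d\lambda}/S^0)$ with the stable homotopy group $\pi_{2d}(\Sigma^2\mathbb{CP}^{d-1}_+)$. Choose a class $\rho$ in this group with nonzero degree on the top cell, and let $\theta\in\pi^{S^1}_{2d-1}(S^0)$ be its boundary. Since $\pi_{2d-1}\SP$ is finite, we can replace $\rho$ by a nonzero multiple so that the underlying class of $\theta$ is zero. Define
\[\theta_k=\Theta_k(\theta)\in\pi_{2d-1}\one.\]
The class $\theta$ vanishes in $\pi_*^{S^1}J=\pi_*\SP$. So $\theta_k$ vanishes in $\pi_*C_k$, and hence in $\pi_*\SP_{K(n)}$.
\end{const}

\begin{prop}\label{prop:theta}
For every such $\rho$, the sequence $(\theta_k)$ has no convergent subsequence.
\end{prop}
\begin{proof}
Suppose otherwise. There are then $\theta_\infty\in\pi_{2d-1}\one$ and $k_1<k_2<\cdots$ with $\theta_{k_i}=\theta_\infty$ in $\pi_*M_i$. The class $\theta_\infty$ vanishes in each $\pi_*L_{K(n)}M_i$, and hence in $\pi_*\SP_{K(n)}$. Form $\Psi$ and $D=D_\lambda$ for this sequence.

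\emph{Step 1: an invariant class.} By \eqref{eq:reduced}, $\Psi(\theta)$ and $\theta_\infty$ agree in $\pi_*(M_r\otimes\Psi S^0)$ for every $r$. Moreover, $\lim^1_r\pi_*(M_r\otimes\Psi S^0)=0$. Indeed, the equations defining $\lim^1$ can be solved in a reduced power by solving the first $i$ of them in the $i$-th coordinate. Therefore $\Psi(\theta)=\theta_\infty$ in $\pi_*\Psi S^0$, and this class vanishes $K(n)$-locally.

It follows that $\Psi(\rho)$ lifts to $\pi_{2d}L_{K(n)}\Psi(S^{d\lambda})$. The image of a lift is a $\G$-invariant class $z\in E_{2d}D$. Put $f=z\beta^{-d}$.

\emph{Step 2: its pole.} Let $bE=\map(ES^1_+,E)$ be Borel $E$-theory. Put $\widetilde\Psi(Z)=\Psi(bE\otimes Z)$ and $\widetilde D=\widetilde\Psi(S^{\infty\lambda})$. There is a lax symmetric monoidal transformation $E\otimes\Psi(Z)\to\widetilde\Psi(Z)$. It is an equivalence when $Z$ is free, because $E\to bE$ is an underlying equivalence. Since $S^{\infty\lambda}/S^{N\lambda}$ is free, we have pullback squares
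\begin{equation}\label{eq:square}
\begin{tikzcd}
E\otimes\Psi(S^{N\lambda})\ar[r]\ar[d]&E\otimes D\ar[d]\\
\widetilde\Psi(S^{N\lambda})\ar[r]&\widetilde D.
\end{tikzcd}
\end{equation}

We have $\pi_0^{S^1}(bE\otimes S^{N\lambda})=x^{-N}E_0[[x]]$, and these groups map multiplicatively to $\pi_0\widetilde\Psi(S^{N\lambda})$. The Hurewicz image of $\rho$ in $\pi_{2d}^{S^1}(bE\otimes S^{d\lambda}/S^0)$ is $\beta^dP(x^{-1})$ for a polynomial $P\in\tau E_0[\tau]$ of degree $d$. Its leading coefficient is a unit times the degree of $\rho$ on the top cell. Since $z$ lifts $\Psi(\rho)$, we obtain
\[f=P(x^{-1})+h\quad\text{in }\pi_0\widetilde D,\]
for some $h\in\pi_0\widetilde\Psi(S^0)$.

\emph{Step 3: a power operation.} By Proposition \ref{prop:infinite}, $D$ has an inertial pair $(g,\phi)$ with $g$ of infinite order. Let $Q$ and $P'$ be given by Proposition \ref{prop:inertia}(2), so that $\phi(Qf)=0$. The maps from $E\otimes D$ and $\widetilde\Psi(S^0)$ to $\widetilde D$ are maps of $\EE_\infty$-$E$-algebras, and so commute with $Q$. The ideal $\mf$ is nilpotent in $\pi_0(M\otimes\widetilde D)$. By \eqref{eq:frob}, in this ring we have
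\[(Qf)^{p^s}=\big(P'(x^{-1})+Qh\big)^{p^s}\qquad\text{for }s\gg0.\]

Put $N=p^s\deg P'$. Since $Qh\in\pi_0\widetilde\Psi(S^0)$, the right side is the image of a class in $\pi_0(M\otimes\widetilde\Psi S^{N\lambda})$ which maps to a unit of $\pi_*(M\otimes\widetilde\Psi J)$. As $J$ is free, this last ring is $E_*(M\otimes\Psi J)$. By \eqref{eq:square}, $(Qf)^{p^s}\in E_0(M\otimes D)$ lifts to a class in $E_0(M\otimes\Psi S^{N\lambda})$ with unit leading coefficient. By Lemma \ref{lem:unit}, $(Qf)^{p^s}$ is a unit. This contradicts $\phi(Qf)=0$.
\end{proof}

\begin{thm}\label{thm:homotopy}
Let $d\ge1$. The kernel of $\pi_{2d-1}\SP_{T(n)}\to\pi_{2d-1}\SP_{K(n)}$ contains $\prod_\N\Z_p$, and $\pi_{2d-1}\SP_{T(n)}\otimes\Q$ has dimension $2^{\aleph_0}$ over $\Q_p$. For each $t\ge1$, the group $\pi_{2d-1}M_i$ contains $\bigoplus_\N\Z/p^t$ for all large $i$.
\end{thm}
\begin{proof}
Apply Proposition \ref{prop:baire} to $\nu_k=\theta_k$. Condition (a) was noted in the construction, and (b) holds because $p$ is nilpotent in $\pi_0M_i$. Condition (c) is Proposition \ref{prop:theta} applied to $p^t\rho$.

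The surjection $\pi_{2d-1}\one\to\widehat\Gamma^d$ is $\Z_p$-linear, and its target contains the submodule $\prod_\N\Z_p$, of rank $2^{\aleph_0}$. This bounds the dimension from below, and Lemma \ref{lem:milnor} gives the matching upper bound.
\end{proof}

\end{document}
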